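\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sig}{\Sigma}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dem}{\noindent\textbf{Proof: }}
\newcommand{\rem}{\noindent\textbf{Remark: }}
\newcommand{\carre}{\hfill$\Box$\medskip}

\newtheorem{RecThm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{ILLUMINATION AND COUNTING OF GEODESICS\\ ON FLAT SURFACES WITH ARBITRARY CONE ANGLES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
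\maketitle

\begin{abstract}
We consider closed flat surfaces with arbitrary cone angles, and in particular billiards in arbitrary polygons. We prove that a light source placed anywhere outside a set of Hausdorff dimension zero illuminates the whole surface except for a set of Hausdorff dimension zero. We also prove that, on every such surface and for almost every pair of points, the number of geodesics of length at most $T$ joining them is asymptotic to $\pi T^2/\Area$. When the holonomy is infinite, for almost every pair these geodesics cannot be blocked by finitely many points. Consequently, a polygon with the finite blocking property is rational. No arithmetic or genericity assumption is made on the surface.
\end{abstract}

\tableofcontents

\section{Introduction}

Flat surfaces with arbitrary cone angles form moduli spaces which resemble the strata of translation surfaces: they have linear charts and a natural volume form \cite{Vee,Thu,Ng}. Much less is known about the geodesics on these surfaces. On a translation surface, one counts the geodesics between two points, or shows that there is at least one, by means of the action of $\mathrm{SL}(2,\R)$ on the stratum. This action is lost as soon as the holonomy is infinite, for instance on the double of an irrational polygon.

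The illumination problem is a good measure of this gap. It asks which points of a polygonal room with mirrored walls are reached by the light of a point source. In a rational polygon only finitely many points stay dark \cite{LMW}. In a general polygon it was not known, as far as we are aware, whether some position of the source leaves a dark set of zero area.

In this paper we treat illumination, counting and blocking on all flat surfaces, working directly on the unit tangent bundle. In the language of billiards, the results read as follows.

\begin{RecThm}\label{thIntro}
Let $P$ be any polygon.
\begin{itemize}
\item[(a)] For every position of the source outside a set of Hausdorff dimension zero, the points of $P$ which are not illuminated form a set of Hausdorff dimension zero.
\item[(b)] For almost every pair $(x,y)\in P\times P$, the number of billiard trajectories from $x$ to $y$ of length at most $T$ is asymptotic to $\pi T^2/\Area(P)$.
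\item[(c)] If $P$ is irrational, then for almost every pair $(x,y)$ no finite subset of $P\setminus\{x,y\}$ meets all the trajectories from $x$ to $y$.
\end{itemize}
\end{RecThm}

The main step is to bound the counting function $y\mapsto N(x,y,T)/\pi T^2$ from below by a smooth function whose Dirichlet energy is only a power of $\log T$. Outside a very small set, such a function is close to its averages over discs of radius $\exp(-(\log T)^c)$. These averages can be computed, because geodesics of length $T$ are already equidistributed at that scale.

\section{Background and statement of main results}

\subsection{Flat surfaces and their geodesics}

Throughout, $\Sig$ is a closed, connected, oriented surface with a flat metric with conical singularities. We fix a nonempty finite set $V$ containing the singular points, and put $\Sig^*=\Sig\setminus V$. By a {\em geodesic} we mean a locally straight path contained in $\Sig^*$; it may cross itself. The {\em holonomy} of $\Sig$ is the group of rotations obtained by parallel transport along loops in $\Sig^*$.

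A {\em polygon} is a compact connected polygonal domain of the plane, possibly with holes. It is {\em rational} if the angle between any two sides is a rational multiple of $\pi$. Billiard trajectories are required to avoid the vertices.

For $x,y\in\Sig^*$, let $N(x,y,T)$ be the number of geodesics from $x$ to $y$ of length at most $T$. The exponential map $\exp_x$ is a local isometry, defined on an open subset of $T_x\Sig$ whose complement is a countable union of half-lines. Hence
\begin{equation}\label{eqMean}
\int_\Sig N(x,y,T)\,dy=\pi T^2 .
\end{equation}

For saddle connections on translation surfaces, quadratic asymptotics were proved for almost every surface by Eskin and Masur \cite{EM}, and in an averaged form for every surface by Eskin, Mirzakhani and Mohammadi \cite{EMM}. For arbitrary polygons, Gutkin and Rams \cite{GR} used mean value formulas like (\ref{eqMean}) to obtain upper bounds $O(T^{2+\eps})$ for almost every position of a point. Fu \cite{Fu} has defined Siegel--Veech measures on moduli spaces of convex flat spheres and described them at small lengths.

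On a translation surface the flow in almost every direction is uniquely ergodic, and polygons with ergodic billiard flow form a residual set \cite{KMS}. The recent preprint \cite{OAI} proves that the billiard flow in every irrational triangle is weakly mixing. Ergodicity implies that almost every source illuminates an open dense set. It gives no direct information on the area of this set, nor on $N(x,y,T)$ at individual points.

\subsection{Illumination and blocking}

\begin{definition}
A point $x\in\Sig^*$ {\em illuminates} $y\in\Sig^*$ if there is a geodesic from $x$ to $y$. The pair $(x,y)$ is {\em finitely blocked} if some finite subset of $\Sig^*\setminus\{x,y\}$ meets every geodesic from $x$ to $y$. The surface has the {\em finite blocking property} if every pair is finitely blocked. The same terms are used for polygons.
\end{definition}

The illumination problem is usually attributed to Straus and was published by Klee \cite{Kl}. Tokarsky \cite{To} found polygons containing two points which do not illuminate each other. For translation surfaces, after the work of Gutkin \cite{Gu}, Monteil \cite{Mo} and Hubert--Schmoll--Troubetzkoy \cite{HST}, the following was proved in \cite{LMW} by means of the orbit closure theorem of \cite{EMM}.

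\begin{RecThm}[Leli\`evre--Monteil--Weiss]
On a translation surface, each point illuminates all but finitely many points. A translation surface has the finite blocking property if and only if it is a branched cover of a flat torus.
\end{RecThm}

Finer results for rational polygons are given in \cite{AW}. We do not use any of these theorems.

\subsection{Main results}

We call a set {\em negligible} if it has Hausdorff dimension zero. A countable union of negligible sets is negligible.

\begin{theorem}\label{thA}
On every flat surface $\Sig$ there is a negligible set $E\supset V$ such that each $x\notin E$ has the following properties.
\begin{itemize}
\item[(i)] There is a negligible set $E_x\supset V$ such that
$$\liminf_{T\to\infty}\frac{N(x,y,T)}{T^2}\ge\frac{\pi}{\Area(\Sig)}\qquad\text{for all }y\notin E_x.$$
In particular, $x$ illuminates every point outside $E_x$.
\item[(ii)] Almost every geodesic ray issued from $x$ is dense in $\Sig$.
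\end{itemize}
\end{theorem}

By (\ref{eqMean}) and Fatou's lemma, the constant in (i) cannot be increased. For almost every pair there is a matching upper bound.

\begin{theorem}\label{thB}
On every flat surface $\Sig$, for almost every $(x,y)\in\Sig\times\Sig$,
$$\lim_{T\to\infty}\frac{N(x,y,T)}{T^2}=\frac{\pi}{\Area(\Sig)}.$$
If the holonomy is infinite, then for almost every $(x,y)$ the pairs formed by the initial and the final direction of these geodesics become equidistributed in the product of the unit circles at $x$ and $y$.
\end{theorem}

\begin{theorem}\label{thC}
If the holonomy of $\Sig$ is infinite, the finitely blocked pairs form a set of measure zero in $\Sig\times\Sig$.
\end{theorem}

Theorem \ref{thIntro} follows by doubling. Indeed, let $\Sig$ be the double of $P$, with $V$ the set of vertices. Its area is $2\Area(P)$, and its holonomy is infinite exactly when $P$ is irrational. The billiard trajectories from $x$ to $y$ correspond bijectively to the geodesics from one lift of $x$ to the two lifts of $y$, and a blocking set in $P$ lifts to a blocking set in $\Sig$.

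Theorem \ref{thB} also gives an analogue of the Eskin--Masur theorem for the volume form $\mu_{\mathrm{Tr}}$ of \cite{Ng}.

\begin{corollary}\label{corMod}
Consider a moduli space of flat surfaces with erasing forest, in the sense of \cite{Ng}, with at least three marked points. Assume that two of the trees are isolated points with cone angle $2\pi$, the other angles being arbitrary. Then on $\mu_{\mathrm{Tr}}$-almost every surface $\Sig$, the number of saddle connections of length at most $T$ between these two points is asymptotic to $\pi T^2/\Area(\Sig)$.
\end{corollary}

\rem Tokarsky's examples show that some exceptional regular points must be allowed in Theorem \ref{thA}. We do not know whether one can take $E=V$, nor whether the dark sets are finite as they are on translation surfaces. Our results say nothing about geodesics between two singular points.

\medskip

The paper is organized as follows. Sections \ref{secEnergy} and \ref{secInv} contain the analytic tools. The smoothed counting function is constructed in Section \ref{secCount}. Theorem \ref{thA} is proved in Section \ref{secA}, Theorem \ref{thB} and Corollary \ref{corMod} in Section \ref{secB}, and Theorem \ref{thC} in Section \ref{secC}. A covering lemma is proved in the appendix.

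\section{Energy inequality}\label{secEnergy}

\subsection{Definitions}

From now on $\Area(\Sig)=1$. Let $M$ be the unit tangent bundle of $\Sig^*$. In a flat chart its points are written $z=(x,\theta)$, and it carries the probability measure $dm=dx\,d\theta/2\pi$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(M,m)$, and an integral without further indication is taken with respect to $m$. Let $d(z)$ be the distance from the base point of $z$ to $V$.

We write $\nabla$ for the gradient with respect to $x$ at fixed $\theta$, and put
$$X=\cos\theta\,\partial_1+\sin\theta\,\partial_2,\qquad Y=-\sin\theta\,\partial_1+\cos\theta\,\partial_2 .$$
These vector fields are globally defined on $M$. They commute, they preserve $m$, and $|\nabla u|^2=|Xu|^2+|Yu|^2$. For $w=(w_1,w_2)\in\R^2$, let $\tau_w$ be the time one map of $w_1X+w_2Y$. It is defined almost everywhere and preserves $m$. The geodesic flow is $\varphi_t=\tau_{(t,0)}$. If a bounded function $f$ is $c$-Lipschitz along almost every orbit of $\varphi_t$, we write $|Xf|\le c$.

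Let $\Dd$ be the space of bounded measurable functions on $M$ which vanish over a neighborhood of $V$ and are smooth in $x$, with each $x$-derivative bounded. No regularity in $\theta$ is required. The operators $X$ and $Y$ are skew-symmetric on $\Dd$.

A {\em flat disc} is an open Euclidean disc $D$, together with an orientation preserving, locally isometric embedding into $\Sig^*$ of the closure of the concentric disc $2D$ of twice the radius. A {\em weight} on $D$ is a strictly positive trigonometric polynomial $p(\theta)$ of mean $1$. When the holonomy is finite, we allow only $p=1$. For a function $u$ on $M$ we put
$$u^p(x)=\frac1{2\pi}\int_0^{2\pi}p(\theta)u(x,\theta)\,d\theta,\qquad x\in 2D .$$
The average of a function $w$ over the disc $B(x,r)$ is denoted by $[w]_{x,r}$. Thus
$$[u^p]_{x,r}=\int u\,g^p_{x,r},\qquad\text{where}\quad g^p_{x,r}=\frac{p(\theta)\one_{B(x,r)}}{\pi r^2}.$$
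We only use centers $x\in D$ and radii $r\le r_0$, where $r_0<1/2$ is less than a quarter of the radius of $D$. Constants $C$ depend only on $\Sig$ and on the flat discs and weights in use.

\subsection{Fourier modes}

Decompose $u\in\Dd$ as $\sum_{n\in\Z}u_n$, where $u_n=\hat u_n(x)e^{in\theta}$ in each chart. Put
$$\En(u)=\|u\|\,\|\nabla Xu\| .$$
The next lemma is a velocity averaging inequality in the spirit of \cite{GLPS}. Its proof uses the raising and lowering operators of Guillemin and Kazhdan \cite{GK}. For harmonic analysis of this kind on flat surfaces with cone points, see \cite{FM}.

\begin{lemma}\label{lmVA}
For $u\in\Dd$ and $k\in\Z$, we have $\|\nabla u_k\|^2\le 4\,\En(u)$.
\end{lemma}

\dem The operators $\eta_\pm=(X\mp iY)/2$ send the $n$-th mode to the $(n\pm1)$-th. They commute and $\eta_+^*=-\eta_-$, so $\|\eta_+v\|=\|\eta_-v\|=\frac12\|\nabla v\|$ for all $v\in\Dd$. Put $h=Xu$. Then $h_n=\eta_+u_{n-1}+\eta_-u_{n+1}$, and therefore
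\begin{align*}
\tfrac14\big(\|\nabla u_{n-1}\|^2-\|\nabla u_{n+1}\|^2\big)&=\mathrm{Re}\,\langle h_n,\eta_+u_{n-1}-\eta_-u_{n+1}\rangle\\
&\le\tfrac12\|\nabla h_n\|\big(\|u_{n-1}\|+\|u_{n+1}\|\big).
\end{align*}
Sum over $n=k+1,k+3,\dots$. The left side telescopes to $\frac14\|\nabla u_k\|^2$, since $\sum\|\nabla u_n\|^2$ is finite. By the Cauchy--Schwarz inequality, the right side is at most $\|\nabla h\|\,\|u\|$. \carre

\begin{lemma}\label{lmAvg}
Let $D$ be a flat disc with a weight $p$. For $u\in\Dd$, $x\in D$ and $r\le r_0$,
$$\int_{2D}|\nabla u^p|^2\,dx\le C\,\En(u),\qquad \Big|[u^p]_{x,r}-\int u\,\Big|\le C\log(1/r)\,\En(u)^{1/2}.$$
\end{lemma}

\dem The function $u^p$ is $\hat u_0$ plus a fixed finite linear combination of the $\hat u_n$ with $n\ne0$. So the first inequality follows from Lemma \ref{lmVA}.

We claim that $\|u_0-\int u\|\le C\|\nabla u_0\|$ and, if the holonomy is infinite, that $\|u_n\|\le C_n\|\nabla u_n\|$ for $n\neq0$. Otherwise there is a sequence of functions of norm $1$ in the $n$-th mode, with mean zero if $n=0$, whose gradients tend to zero. Apply the Poincar\'e inequality on each triangle of a geodesic triangulation of $\Sig$. It follows that a subsequence converges in $L^2$ to a function of norm $1$ with zero gradient. In each chart this limit has the form $ce^{in\theta}$ with $c\ne0$. For $n=0$ this contradicts the vanishing of the mean. For $n\ne0$ it forces the order of every element of the holonomy to divide $n$. The claim is proved.

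Hence $w=u^p-\int u$ has $L^2(2D)$-norm at most $C\En(u)^{1/2}$, and the same bound holds for $|[w]_{x,t}|$ when $r_0\le t\le2r_0$. The Poincar\'e inequality on a disc gives
\begin{equation}\label{eqPoinc}
\big|[w]_{x,t/2}-[w]_{x,t}\big|^2\le C\int_{B(x,t)}|\nabla w|^2\,dx .
\end{equation}
We conclude by halving the radius at most $C\log(1/r)$ times. \carre

\subsection{Smoothing}

Fix a smooth radial function $\rho\ge0$ of integral $1$, supported in the unit disc of $\R^2$. Put $\rho_\eps(w)=\eps^{-2}\rho(w/\eps)$ and
$$S_\eps f=\int_{\R^2}\rho_\eps(w)\,f\circ\tau_w\,dw .$$
The operator $S_\eps$ is a self-adjoint contraction of $L^2(M)$ which preserves positivity, constants and integrals. On $\{d>\eps\}$ it is the convolution with $\rho_\eps$ in the variable $x$, computed in developed coordinates at fixed $\theta$.

\begin{lemma}\label{lmSmooth}
Let $f$ be bounded, Lipschitz along orbits, and equal to zero on $\{d\le3\eps\}$. Then $S_\eps f\in\Dd$, and $\|\nabla^iXS_\eps f\|\le C\eps^{-i}\|Xf\|$ for $i=0,1,2$. In particular,
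$$\En(S_\eps f)\le C\eps^{-1}\|f\|\,\|Xf\| .$$
\end{lemma}

\dem Both $S_\eps f$ and $S_\eps Xf$ vanish on $\{d<2\eps\}$. On $\{d>\eps\}$, convolution commutes with $X$. Thus $XS_\eps f=S_\eps Xf$. Now let the derivatives fall on $\rho_\eps$, and use the invariance of $m$ under $\tau_w$. \carre

The cost of avoiding the singularities is measured by the following bound, valid for small $\eps$ and $\ell\ge\eps$:
\begin{equation}\label{eqTube}
m\{z:\ d(\varphi_tz)\le4\eps\text{ for some }|t|\le\ell\}\le C\eps\ell .
\end{equation}
Indeed, during the time interval $[-2\ell,2\ell]$ such an orbit spends a time at least $\eps$ in the set $\{d\le5\eps\}$, which has measure at most $C\eps^2$.

\section{Almost invariant functions}\label{secInv}

In this section we show that a function which varies slowly along geodesics has nearly the same average over all discs which are not too small.

\begin{proposition}\label{prInv}
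Let $D$ be a flat disc with a weight $p$, and let $T$ be large. If $0\le f\le1$ and $|Xf|\le1/T$, then for all $x\in D$ and $T^{-1/4}\le r\le r_0$,
$$\Big|\int f\,g^p_{x,r}-\int f\,\Big|\le C\log(1/r)\,(\log T)^{-1/5}.$$
\end{proposition}

\rem Applied to invariant functions, the proposition shows that the geodesic flow is ergodic when the holonomy is infinite. For triangles this is part of the theorem of \cite{OAI}, whose statement prompted the argument below. We have not compared the two proofs, and we make no claim of priority for ergodicity. What we need is the rate and the uniformity in $x$.

\medskip

\dem Write $g=g^p_{x,r}$. Replacing $f$ by $1-f$, we see that it suffices to bound $\int fg$ from below. Let $I$ be the set of powers of $2$ in $[T^{-1},T^{-1/2}]$. Its cardinality $k$ is comparable to $\log T$. Put $\delta=k^{-1/5}$. For $\eps\in I$, define
$$\chi_\eps(z)=\min\Big(1,\ \frac\eps\delta\inf\{|t|:\ d(\varphi_tz)\le3\eps\}\Big).$$
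This function vanishes on $\{d\le3\eps\}$ and satisfies $|X\chi_\eps|\le\eps/\delta$. By (\ref{eqTube}), it equals $1$ outside a set of measure at most $C\delta$. Hence
$$\|X(\chi_\eps f)\|\le C\eps\delta^{-1/2}+T^{-1}\le C\eps\delta^{-1/2}.$$

Put $u_\eps=S_\eps(\chi_\eps f)$ and $h_\eps=Xu_\eps$. By Lemma \ref{lmSmooth}, $\|\nabla^ih_\eps\|\le C\delta^{-1/2}\eps^{1-i}$ for $i=0,1,2$. An integration by parts gives, for $\eps'\le\eps$,
$$|\langle\nabla h_\eps,\nabla h_{\eps'}\rangle|=|\langle(X^2+Y^2)h_\eps,h_{\eps'}\rangle|\le C\delta^{-1}\eps'/\eps .$$
Therefore the average $u=\frac1k\sum_{\eps\in I}u_\eps$ satisfies $\|\nabla Xu\|^2\le C/(\delta k)$. Since $\|u\|\le1$, we get
$$\En(u)^{1/2}\le C(\delta k)^{-1/4}=C\delta .$$
We also have $\int u\ge\int f-C\delta$. By Lemma \ref{lmAvg},
$$\int ug\ge\int f-C\delta\log(1/r).$$
Finally, $\|S_\eps g-g\|_{L^1}\le C\eps/r\le CT^{-1/4}$. Thus $\int u_\eps g\le\int fS_\eps g\le\int fg+CT^{-1/4}$ for each $\eps\in I$, and the proposition follows. \carre

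\begin{corollary}\label{corMean}
Let $T$ be large, and let $\omega\ge0$ be a compactly supported function on $\R$ with integral $c\le1$ and total variation at most $4/T$. Put $Af=\int\omega(t)f\circ\varphi_t\,dt$. Then, for $x\in D$ and $T^{-1/8}\le r\le r_0$,
$$\|Ag^p_{x,r}-c\|_{L^1}\le C\log(1/r)\,(\log T)^{-1/5}.$$
\end{corollary}

\dem If $0\le h\le1$, the function $f=A^*h$ satisfies $0\le f\le1$ and $|Xf|\le4/T$. Moreover $\int h\,(Ag^p_{x,r}-c)=\int fg^p_{x,r}-\int f$. Apply Proposition \ref{prInv}, taking for $h$ the indicator functions of the sets where $Ag^p_{x,r}-c$ is positive and negative. \carre

\section{Smoothed counting function}\label{secCount}

\subsection{Definitions}

Fix flat discs $D,D'$ with weights $p,q$. For $x\in D$ and $y\in 2D'$, put
$$K^{p,q}_T(x,y)=\frac1{\pi T^2}\sum_\gamma p(\theta_\gamma)\,q(\theta'_\gamma).$$
Here $\gamma$ runs over the nonconstant geodesics from $x$ to $y$ of length at most $T$, and $\theta_\gamma,\theta'_\gamma$ are the initial and final directions of $\gamma$. For $p=q=1$ we write $K_T$; this function is defined on all of $\Sig^*\times\Sig^*$.

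Let $T$ be large, and set
$$L=\log T,\qquad\delta=L^{-3},\qquad\eps=\delta/T .$$
Put $t(z)=\inf\{|t|:\ d(\varphi_tz)\le4\eps\}$ and $\chi=\min\big(1,(t(z)-2T)_+/T\big)$. If $\chi(z)>0$, the orbit of $z$ stays in $\{d>4\eps\}$ for all times in $[-2T,2T]$. By (\ref{eqTube}),
\begin{equation}\label{eqChi}
|X\chi|\le1/T,\qquad\int(1-\chi)\le C\delta .
\end{equation}
Next, put
$$\omega(t)=\frac2{T^2}\Big(\min\Big(t-1,\ \frac{T-1-t}\delta\Big)\Big)_+,\qquad Af=\int\omega(t)\,f\circ\varphi_t\,dt .$$
The function $\omega$ is supported in $[1,T-1]$, where $\omega(t)\le2t/T^2$. Its total variation is at most $4/T$, its integral lies in $[1-C\delta,1]$, and $|\omega'|\le2/(\delta T^2)$.

For $x\in D$, let $b_x(x',\theta)=\rho_\eps(x'-x)\,p(\theta)$. We define
$$F_x=A^*(\chi b_x)=\int\omega(t)\,(\chi b_x)\circ\varphi_{-t}\,dt,\qquad w_x=(S_\eps F_x)^q\quad\text{on }2D'.$$
Thus $F_x$ is the density of the light emitted near $x$ along rays which keep away from $V$, and $w_x$ is our smoothed counting function. All these objects depend on $T$.

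\subsection{Comparison with the counting function}

\begin{lemma}\label{lmComp}
For every $x\in D$ and every $y\in2D'$, we have $w_x(y)\le(1+C\eps)K^{p,q}_T(x,y)$. If $p=q=1$, then $w_x$ is defined on all of $\Sig^*$, and $w_x\le K_T(x,\cdot)$ there.
\end{lemma}

\dem Identify $T_x\Sig$ with $\C$. Let $W$ be the set of $\zeta\in\C$ such that $1/2\le|\zeta|\le T$ and the geodesic $\gamma_\zeta(s)=\exp_x(s\zeta)$, $0\le s\le1$, exists and stays at distance at least $\eps$ from $V$. The set $W$ is compact. Put
$$R(y)=\frac1{\pi T^2}\sum_{\zeta\in W,\ \exp_x\zeta=y}p(\theta_{\gamma_\zeta})\,q(\theta'_{\gamma_\zeta})\ \le\ K^{p,q}_T(x,y).$$
Since $\exp_x$ is a local isometry near $W$, the function $R$ is upper semicontinuous.

By definition, the measure $w_x(y)\,dy$ is obtained as follows. Choose $(\xi,\theta,t,\xi')$ according to the measure
$$\rho_\eps(\xi)\,d\xi\ \frac{d\theta}{2\pi}\ \omega(t)\,dt\ \rho_\eps(\xi')\,d\xi' .$$
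Start from $z=(x+\xi,\theta)$, follow the geodesic for time $t$, and then move by the vector $\xi'$ in the developed coordinates. Give the endpoint the mass $\chi(z)p(\theta)q(\theta')$, where $\theta'$ is the final direction of the geodesic in the chart $2D'$.

Suppose that $\chi(z)>0$. Then the $4\eps$-neighborhood of the segment $[\xi,\xi+te^{i\theta}]$ maps to $\Sig^*$ by a local isometry. The segment from $0$ to $\zeta=\xi+te^{i\theta}+\xi'$ lies within distance $\eps$ of this segment. Hence $\zeta\in W$, and the endpoint above is $\exp_x\zeta$. As $t\ge1$, the directions of $\gamma_\zeta$ differ from $\theta$ and $\theta'$ by at most $C\eps$. So the mass is at most $(1+C\eps)\,p(\theta_{\gamma_\zeta})\,q(\theta'_{\gamma_\zeta})$.

The distribution of $te^{i\theta}$ has density $\omega(t)/2\pi t\le1/\pi T^2$ in the plane, and therefore the density of $\zeta$ is also at most $1/\pi T^2$. It follows that $w_x\le(1+C\eps)R$ almost everywhere. Since $w_x$ is continuous and $R$ is upper semicontinuous, the inequality holds everywhere. If $p=q=1$, the chart $2D'$ and the factor $1+C\eps$ are not needed. \carre

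\subsection{Bound on the energy}

A single ray may return very often to the $\eps$-neighborhood of $x$, so the mass of $F_x$ could a priori be concentrated on a very small set. We control this by applying the energy inequality at the source itself.

\begin{lemma}\label{lmEnergy}
For every $x\in D$, we have $\displaystyle\int_{2D'}|\nabla w_x|^2\,dy\le CL^{11}$.
\end{lemma}

\dem Put $h=\chi b_x$. Let $\beta:\R\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $[0,1]$, and supported in $[-1,2]$. Define
$$G=\frac1T\int_0^Th\circ\varphi_{-t}\,dt,\qquad H=\frac1T\int\beta(t/T)\,h\circ\varphi_{-t}\,dt .$$
Then $G\le H$, $\int H\le3$, and $H$ vanishes on $\{d\le4\eps\}$. Both $H$ and $T|XH|$ are bounded by $G\circ\varphi_T+G+G\circ\varphi_{-T}$. By Lemma \ref{lmSmooth},
$$\En(S_\eps H)\le\frac{C}{\eps T}\|G\|^2=C\delta^{-1}\|G\|^2 .$$
Since $h\ge0$ and the flow preserves $m$,
$$\|G\|^2=\frac1{T^2}\int_0^T\!\!\int_0^T\langle h,h\circ\varphi_{-|t-s|}\rangle\,ds\,dt\le2\langle h,G\rangle\le2\langle h,H\rangle .$$
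Now $h\le C\eps^{-2}\one_{B(x,\eps)}\le C\,S_\eps g^1_{x,2\eps}$. Lemma \ref{lmAvg}, with the weight $1$ and the radius $2\eps$, gives
$$\|G\|^2\le C\int(S_\eps H)\,g^1_{x,2\eps}\le C+CL\delta^{-1/2}\|G\| .$$
The function $G$ is bounded, so $\|G\|$ is finite, and we deduce that $\|G\|^2\le CL^2\delta^{-1}$.

Finally, $F_x$ vanishes on $\{d\le4\eps\}$, and we have $0\le F_x\le2G$ and $|XF_x|\le2G/(\delta T)$. By Lemmas \ref{lmAvg} and \ref{lmSmooth},
$$\int_{2D'}|\nabla w_x|^2\,dy\le\frac{C}{\eps\delta T}\|G\|^2\le CL^2\delta^{-3}=CL^{11}.$$
\carre

\section{Proof of Theorem \ref{thA}}\label{secA}

We work along the sequence $T_j=e^{\sqrt j}$, for which $L=j^{1/2}$. Since $T_{j+1}/T_j\to1$ and $T^2K_T^{p,q}$ is nondecreasing in $T$, the upper and lower limits of $K^{p,q}_T$ can be computed along this sequence.

To pass from averages to values at points, we use the following form of a classical fact about Sobolev functions. It is proved in Appendix \ref{appCover}.

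\begin{lemma}\label{lmCover}
Let $(w_i)$ be a sequence of $C^1$ functions on $2D$, and let $r_i\le r_0$ be radii such that
$$\sum_ir_i^s\int_{2D}|\nabla w_i|^2\,dx<\infty\qquad\text{for every }s>0 .$$
Then $w_i(x)-[w_i]_{x,r_i}\to0$ for all $x\in D$ outside a negligible set.
\end{lemma}

\subsection{Choice of the source}

We keep the notation of Section \ref{secCount}. Put $r=\exp(-L^{1/20})$. Choose a set $\Lambda_T\subset D'$ with at most $Cr^{-4}$ elements, such that every point of $D'$ is within distance $r^2$ of $\Lambda_T$. For $y\in\Lambda_T$, put
$$f_y=\chi\cdot\min\big(1,Ag^q_{y,r}\big),\qquad v_y=(S_\eps f_y)^p\quad\text{on }2D.$$
Note that $v_y(x)=\int b_xf_y$ for $x\in D$.

\begin{lemma}\label{lmSource}
For all $x\in D$ outside a negligible set, $\min_{y\in\Lambda_T}v_y(x)\to1$ along the sequence $(T_j)$.
\end{lemma}

\dem All the estimates below are uniform in $y\in\Lambda_T$. By Corollary \ref{corMean}, we have $\|Ag^q_{y,r}-1\|_{L^1}\le CL^{-3/20}$. Together with (\ref{eqChi}), this gives $\int f_y\to1$. We also have
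$$|Xf_y|\le\frac{C}{Tr^2}\le T^{-1/2}.$$
Put $r'=\exp(-L^{1/10})$. By Proposition \ref{prInv}, with $\sqrt T$ in place of $T$,
$$[v_y]_{x,r'}=\int f_y\,g^p_{x,r'}+O(\eps/r')=\int f_y+O(L^{-1/10})\longrightarrow1$$
for every $x\in D$. On the other hand, Lemmas \ref{lmAvg} and \ref{lmSmooth} give $\int_{2D}|\nabla v_y|^2\,dx\le C\delta^{-1}r^{-2}$. For $T=T_j$ and $s>0$, it follows that
$$\sum_{y\in\Lambda_T}(r')^s\int_{2D}|\nabla v_y|^2\,dx\le Cj^{3/2}\exp\big(6j^{1/40}-sj^{1/20}\big),$$
which is summable in $j$. Arrange the functions $v_y$, for all $j$ and all $y\in\Lambda_{T_j}$, in a single sequence, and apply Lemma \ref{lmCover}. \carre

\subsection{Lower bound}

\begin{proposition}\label{prLower}
Suppose that $x\in D$ satisfies the conclusion of Lemma \ref{lmSource}. Then $\liminf_{T\to\infty}K^{p,q}_T(x,y)\ge1$ for all $y\in D'$ outside a negligible set.
\end{proposition}

\dem Put $\bar r=r+2r^2$. Given $y\in D'$, choose $y'\in\Lambda_T$ within distance $r^2$ of $y$. Since $\eps\le r^2$, we have $S_\eps g^q_{y,\bar r}\ge(r/\bar r)^2g^q_{y',r}$. Therefore
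$$[w_x]_{y,\bar r}=\int F_x\,S_\eps g^q_{y,\bar r}\ \ge\ \Big(\frac r{\bar r}\Big)^2\int\chi b_x\,Ag^q_{y',r}\ \ge\ \Big(\frac r{\bar r}\Big)^2v_{y'}(x),$$
and the last quantity tends to $1$ along $(T_j)$. By Lemma \ref{lmEnergy}, for $T=T_j$ and $s>0$,
$$\bar r^{\,s}\int_{2D'}|\nabla w_x|^2\,dy\le C\,3^sj^{11/2}\exp(-sj^{1/40}),$$
which is summable. By Lemma \ref{lmCover}, we get $\liminf_jw_x(y)\ge1$ for all $y\in D'$ outside a negligible set. Lemma \ref{lmComp} completes the proof. \carre

\subsection{End of the proof}

Choose a countable family of flat discs which covers $\Sig^*$, and such that every nonempty open set contains $2D'$ for some disc $D'$ of the family. Take $p=q=1$. Let $E$ be the union of $V$ and of the exceptional sets of Lemma \ref{lmSource}, over all pairs $(D,D')$ in the family. Then $E$ is negligible, and (i) follows from Proposition \ref{prLower}.

For (ii), let $x\in D\setminus E$ and $y\in\Lambda_T$. Suppose that $f_y(x',\theta)>0$ for some $x'\in B(x,\eps)$. Then the orbit of $(x',\theta)$ enters $B(y,r)$ before time $T$, while staying in $\{d>4\eps\}$. So the parallel ray from $x$ enters $2D'$. The normalized measure of the set of directions at $x$ whose ray meets $2D'$ is thus at least $v_y(x)$, which tends to $1$. This holds for each $D'$ in the family, and (ii) follows. \carre

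\section{Proof of Theorem \ref{thB}}\label{secB}

\subsection{Upper bound}

By Theorem \ref{thA} and Fubini's theorem, $\liminf K_T(x,y)\ge1$ for almost every pair. We prove that $\limsup K_T(x,y)\le1$ almost everywhere on $D\times D'$. We take $p=q=1$ and $T=T_j$.

First, the geodesics discarded by the smoothing are rare. By Lemma \ref{lmComp}, we have $K_T(x,y)-w_x(y)\ge0$. By (\ref{eqMean}) and (\ref{eqChi}), and since $\int_Db_x\,dx\le1$ at every point of $M$,
$$\int_D\int_\Sig\big(K_T(x,y)-w_x(y)\big)\,dy\,dx=\int_D\Big(1-\int\omega\,dt\int\chi b_x\Big)dx\le C\delta=Cj^{-3/2}.$$
This is summable, so $K_T(x,y)-w_x(y)\to0$ for almost every pair.

Next, we group the times into blocks $2^i\le\log T<2^{i+1}$, and use the radius $r_i=\exp(-2^{i/20})$ throughout the $i$-th block. By Lemmas \ref{lmEnergy} and \ref{lmCover}, for each $x\in D$ we have $w_x(y)-[w_x]_{y,r_i}\to0$ for almost every $y\in D'$. Put
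$$B_Tf=\frac2{T^2}\int_0^Tt\,f\circ\varphi_t\,dt,\qquad g=g^1_{y,r_i}.$$
Using Lemma \ref{lmComp} and polar coordinates at $x$, we get
\begin{equation}\label{eqUp}
[w_x]_{y,r_i}\le[K_T(x,\cdot)]_{y,r_i}=\frac1{2\pi}\int_0^{2\pi}B_Tg(x,\theta)\,d\theta .
\end{equation}

It remains to bound (\ref{eqUp}) simultaneously for all $T$ in the $i$-th block. Let $U=\exp(2^{i-1})$, so that $T\ge U^2$, and put
$$h=B_Ug-1,\qquad h^*_{i,y}=\sup_{\ell>0}\frac1\ell\int_0^\ell|h|\circ\varphi_t\,dt .$$
For $0\le s\le U$ we have $|B_T(g\circ\varphi_s-g)|\le4UT^{-1}r_i^{-2}$. Hence
\begin{equation}\label{eqMax}
|B_Tg-1|\le|B_Th|+4U^{-1}r_i^{-2}\le2h^*_{i,y}+4U^{-1}r_i^{-2},
\end{equation}
and the last term tends to zero. By Corollary \ref{corMean}, $\|h\|_{L^1}\le C2^{-3i/20}$. The maximal ergodic theorem states that $m\{h^*_{i,y}>a\}\le\|h\|_{L^1}/a$ for $a>0$. Since $h^*_{i,y}\le r_i^{-2}$, it follows that
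$$\int h^*_{i,y}\le r_i+\|h\|_{L^1}\int_{r_i}^{r_i^{-2}}\frac{da}a\le C2^{-i/10}.$$
Integrate over $y\in D'$ and sum over $i$. We find that $\int_0^{2\pi}h^*_{i,y}(x,\theta)\,d\theta\to0$ for almost every $(x,y)$. By (\ref{eqMax}), the right side of (\ref{eqUp}) tends to $1$ for almost every pair. This proves the first assertion of the theorem.

\subsection{Equidistribution of directions}

Assume that the holonomy is infinite. Choose a countable set of weights which is uniformly dense in the set of continuous nonnegative functions of mean $1$. For almost every $(x,y)\in D\times D'$, we have $K_T(x,y)\to1$ and, by Proposition \ref{prLower}, $\liminf K_T^{p,q}(x,y)\ge1$ for all $p,q$ in this set.

Fix such a pair. Let $\sigma_T$ be the measure on the torus which gives the mass $1/\pi T^2$ to $(\theta_\gamma,\theta'_\gamma)$ for each geodesic $\gamma$ from $x$ to $y$ of length at most $T$. Any weak limit $\sigma$ of the $\sigma_T$ is a probability measure. It satisfies $\int p(\theta)q(\theta')\,d\sigma\ge1$ for all continuous $p,q\ge0$ of mean $1$. So $\sigma$ dominates the normalized Lebesgue measure on open rectangles, hence on all open sets, and the two measures are equal. Theorem \ref{thB} is proved. \carre

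\subsection{Proof of Corollary \ref{corMod}}

\begin{lemma}\label{lmInterior}
For almost every pair $(x,y)$, no geodesic from $x$ to $y$ passes through $x$ or $y$ at an interior time.
\end{lemma}

\dem There are countably many geodesics from $x$ to itself. If a geodesic from $x$ to $y$ returns to $x$, then $y$ lies on the ray which extends one of them. For fixed $x$, such points $y$ form a null set. The same holds with $x$ and $y$ exchanged. \carre

In the charts of \cite{Ng}, the coordinates are the edge vectors of a geodesic triangulation, and $\mu_{\mathrm{Tr}}$ is a Lebesgue measure. Moving the two regular marked points on a fixed surface adds to each edge vector the difference of the displacements of its endpoints. This is a translation along a fixed complex plane in the chart. By Theorem \ref{thB} and Lemma \ref{lmInterior}, the asymptotic formula holds almost everywhere on each translate of this plane. The corollary follows from Fubini's theorem. \carre

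\section{Proof of Theorem \ref{thC}}\label{secC}

We show that, for a generic pair, passing through a given point imposes a relation between the initial and final directions of a geodesic.

Cover $\Sig^*$ by countably many flat discs, each with fixed coordinates. Let $x\in D$, $y\in D'$, $z\in D''$, and let $\gamma$ be a geodesic from $x$ to $y$ with a chosen interior passage through $z$. Continue the chart $D''$ along $\gamma$ in both directions. We obtain orientation preserving isometries $a_\gamma,a'_\gamma$ of the plane such that $\gamma$ develops onto the segment from $a_\gamma x$ to $a'_\gamma y$. These isometries belong to a fixed countable set $\mathcal G$, because there are countably many homotopy classes of paths between the discs.

For $(a,a')\in\mathcal G^2$, the line through $ax$ and $a'y$ has homogeneous coordinates $(ax,1)\times(a'y,1)\in\R^3$. Given three such pairs, the determinant of the three vectors is a polynomial in $(x,y)$. Call $(x,y)\in D\times D'$ {\em generic} if it satisfies the conclusion of Lemma \ref{lmInterior}, and if each of these polynomials which vanishes at $(x,y)$ vanishes identically. Almost every pair is generic.

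\begin{lemma}\label{lmCurve}
Let $(x,y)$ be generic, and let $z\in\Sig^*\setminus\{x,y\}$. The pairs of directions $(\theta_\gamma,\theta'_\gamma)$ of the geodesics from $x$ to $y$ which pass through $z$ lie in a closed subset of the torus of measure zero.
\end{lemma}

\dem Choose a disc $D''$ containing $z$. For a geodesic $\gamma$ as above and $(x',y')$ near $(x,y)$, let $\ell_\gamma(x',y')$ be the line through $a_\gamma x'$ and $a'_\gamma y'$. If all the lines $\ell_\gamma(x,y)$ coincide, there are at most two geodesics to consider, since none of them contains $x$ or $y$ in its interior.

Otherwise, choose $\gamma_1,\gamma_2$ whose lines are distinct. For $(x',y')$ near $(x,y)$, the lines $\ell_{\gamma_1}(x',y')$ and $\ell_{\gamma_2}(x',y')$ meet at one point $Z(x',y')$. The map $Z$ is smooth and $Z(x,y)=z$. Write its differential at $(x,y)$ as $Q\,dx+Q'\,dy$, where $Q,Q'$ are real $2\times2$ matrices.

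Let $\gamma$ be any geodesic from $x$ to $y$ through $z$. The determinant associated with $\gamma_1,\gamma_2,\gamma$ vanishes at $(x,y)$, hence identically. So $Z(x',y')\in\ell_\gamma(x',y')$ near $(x,y)$. In other words,
$$Z(x',y')=(1-t)\,a_\gamma x'+t\,a'_\gamma y',$$
where $t$ is a smooth function with $0<t(x,y)<1$. Let $\nu$, $\nu_x$, $\nu_y$ be the left unit normals to $\gamma$ at $z$, $x$, $y$, in the respective charts. Differentiate the last identity at $(x,y)$ and take the scalar product with $\nu$. The term containing $dt$ disappears, and we obtain
$$Q^{\top}\nu=(1-t)\,\nu_x,\qquad Q'^{\top}\nu=t\,\nu_y .$$
The matrices $Q$ and $Q'$ do not depend on $\gamma$. If $Q$ is singular, $\nu_x$ takes at most two values. If $Q'$ is singular, the same is true of $\nu_y$. If both are invertible, $\nu_y$ is the unit vector in the direction of $Q'^{\top}(Q^{\top})^{-1}\nu_x$, so $(\nu_x,\nu_y)$ lies on the graph of a fixed continuous map of the circle. In each case the lemma follows. \carre

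If a generic pair is finitely blocked, then by Lemma \ref{lmCurve} all its pairs of directions lie in a closed set of measure zero. They are then not equidistributed. By Theorem \ref{thB}, this happens only for a set of pairs $(x,y)$ of measure zero. \carre

\appendix

\section{Proof of Lemma \ref{lmCover}}\label{appCover}

Fix $s>0$ and $a>0$. Let $Z_i$ be the set of $x\in D$ for which there exists $t\le r_i$ with
$$\int_{B(x,t)}|\nabla w_i|^2\,dx>a\,(t/r_i)^s .$$
By Vitali's covering lemma, there is a disjoint family of such discs $B(x_k,t_k)$ such that the discs $B(x_k,5t_k)$ cover $Z_i$. We have
$$\sum_kt_k^s\le\frac{r_i^s}a\int_{2D}|\nabla w_i|^2\,dx ,$$
and the right side is summable in $i$. Hence the set of points which belong to infinitely many $Z_i$ has zero $s$-dimensional Hausdorff measure.

If $x\in D\setminus Z_i$, apply (\ref{eqPoinc}) with $t=2^{-k}r_i$ for all $k\ge0$. Since $w_i$ is continuous, this gives
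$$\big|w_i(x)-[w_i]_{x,r_i}\big|\le C\sqrt a\,\sum_{k\ge0}2^{-ks/2}.$$
Let $a$ tend to zero along a sequence. We conclude that the set of $x\in D$ at which $w_i(x)-[w_i]_{x,r_i}$ does not tend to zero has zero $s$-dimensional Hausdorff measure. This holds for every $s>0$, so the set is negligible. \carre

\end{document}
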